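\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\IN}{\mathcal{I}_N}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hydrodynamic limit beyond shocks]{Hydrodynamic limit beyond shocks for non-attractive particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a 1-d lattice gas, with finite range dynamics and one conserved quantity, have an invariant Gibbs measure. In the Euler scaling, its density is expected to follow the entropy solution of a scalar conservation law. After the formation of shocks, the available proofs require an order-preserving dynamics, or an artificial viscosity which diverges on the microscopic scale. We prove the hydrodynamic limit for all times with neither hypothesis. The result covers arbitrary initial profiles if the flux is convex or concave. For other fluxes, it covers the profiles whose values satisfy a monotonicity condition on the shock speeds. We deduce that Yau's relative entropy estimate remains true after the shocks. The proof uses a weighted relative entropy with shifts at the microscopic level. The weights and the shifts are random, and are generated by the height function of the particle system.
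\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a system of particles on $\ZZ$, with at most $K$ particles per site. A configuration is $\om=(\om_i)_{i\in\ZZ}\in S^\ZZ$, where $S=\{0,\dots,K\}$. Fix $r\geq2$, and denote by $B_i=\{i+1,\dots,i+r\}$ the blocks of length $r$. The Markov process $\om(t)$ has generator
\begin{equation}\label{gen}
L=\sum_{i\in\ZZ}L_i,\qquad L_i\phi(\om)=\sum_{\xi\in S^r}c(\om_{B_i},\xi)\,\big[\phi(\om^{i,\xi})-\phi(\om)\big].
\end{equation}
Here $\om^{i,\xi}$ is obtained from $\om$ by writing the word $\xi$ in $B_i$. The rates $c\geq0$ are fixed, and $c(\xi,\xi)=0$. We work under the following hypotheses.

\begin{assumption}\label{assum} Assumptions on the dynamics.
\begin{itemize}
\item[(a)] If $c(\zeta,\xi)>0$, then $\sum_j\zeta_j=\sum_j\xi_j$.
\item[(b)] If $\om'\in S^\ZZ$ is obtained from $\om\in S^\ZZ$ by moving one particle to a neighboring site, then at least one of the transitions $\om\to\om'$, $\om'\to\om$ has a positive rate.
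\item[(c)] There exist $m\geq1$ and $V:S^{m+1}\to\RR$ such that, with $V_i=V(\om_{i-m},\dots,\om_i)$, the measure $\exp(-\sum_iV_i)$ is invariant for the dynamics on every large enough ring $\ZZ/n\ZZ$.
\end{itemize}
For $\rho\in[0,K]$, let $\nu_\rho$ be the Gibbs measure on $S^\ZZ$ with interaction $V$ and density $\rho$ (see Section \ref{sec:prelim}), and let $E_\rho$ be its expectation. The flux and the Rankine--Hugoniot speed are
\begin{equation}\label{flux}
f(\rho)=E_\rho\Big[L_0\sum_{j=1}^rj\om_j\Big],\qquad \sigma(b,\rho)=\frac{f(\rho)-f(b)}{\rho-b}.
\end{equation}
\begin{itemize}
\item[(d)] $J$ is an interval, relatively open in $[0,K]$, such that the functions $\sigma(b,\cdot)$, $b\in J$, are all nondecreasing, or all nonincreasing, on $[0,K]\setminus\{b\}$.
\end{itemize}
\end{assumption}

Assumption (a) is the conservation of mass, and (b) excludes other conserved quantities. Assumption (c) provides an entropy. It includes the case of invariant product measures. Assumption (d) holds with $J=[0,K]$ as soon as $f$ is convex or concave. It is the scalar form of the monotonicity of the speed along shock curves, which is assumed in the theory of $a$-contraction \cite{CKV}. Nothing is assumed on the monotonicity of the dynamics.

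\vskip0.1cm
The standard example is the driven lattice gas of Katz, Lebowitz and Spohn \cite{KLS}. There $K=1$, and a particle jumps from $i$ to an empty site $i+1$ with rate
\begin{equation}\label{KLS}
1+\delta(1-\om_{i-1}-\om_{i+2})+\eps(\om_{i-1}-\om_{i+2}),\qquad |\delta|,|\eps|<1.
\end{equation}
It verifies (a)--(c) with $V_i=\kappa\,\om_{i-1}\om_i$ and $e^\kappa=(1+\eps)/(1-\eps)$. Its flux is
\[
f=z\Big[1+\eps+(\delta-\eps)\frac z\rho-(\delta+\eps)\frac z{1-\rho}\Big],\qquad z=\frac{2\rho(1-\rho)}{1+\sqrt{1-4(1-e^{-\kappa})\rho(1-\rho)}}.
\]
For $\eps=0$ this is $\rho(1-\rho)(1+\delta(1-2\rho))$. Hence $f$ is concave for $(\delta,\eps)$ in a neighborhood of $(-\frac13,\frac13)\times\{0\}$. For $\eps=0$ and $\delta>\frac13$, the flux has an inflection point, and (d) holds with $J=[0,\frac{1-\delta}{2\delta})$.

A process is called \emph{attractive} if it preserves the stochastic order of configurations. For \eqref{KLS}, this happens only when $\delta=\eps=0$. Indeed, take two ordered configurations equal to $(1,0)$ at the sites $(i,i+1)$. Comparing the evolutions of $\om_i$ and of $\om_{i+1}$ forces the two jump rates to be equal.

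\vskip0.3cm
The expected macroscopic equation is
\begin{equation}\label{cl}
u_t+(f(u))_x=0,\qquad u(0,\cdot)=u^0,\qquad t>0,\ x\in\RR.
\end{equation}
We study a sequence of copies $\om^N$ of the process \eqref{gen}. Their initial laws are only required to verify a law of large numbers.

\begin{definition}[Initial profile]\label{def:profile}
The sequence $\om^N$ has initial profile $u^0:\RR\to[0,K]$ if, for every $\phi\in C_c(\RR)$, the sum $\frac1N\sum_i\phi(i/N)\,\om^N_i(0)$ converges in probability to $\int\phi\,u^0\,dx$.
\end{definition}

We can now state the main theorem.

\begin{theorem}\label{theo}
Let the process \eqref{gen} verify Assumption \ref{assum}. Let $u^0$ be measurable, with values in a compact interval $I\subset J$, and let $u$ be the Kruzhkov solution of \eqref{cl}. If $\om^N$ has initial profile $u^0$, then for every $T>0$ and $\phi\in C_c(\RR)$,
\[
\sup_{0\leq t\leq T}\Big|\frac1N\sum_{i\in\ZZ}\phi\Big(\frac iN\Big)\om^N_i(Nt)-\int_\RR\phi(x)u(t,x)\,dx\Big|\longrightarrow0\qquad\text{in probability}.
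\]
In particular, if $f$ is convex or concave, this holds for every initial profile.
\end{theorem}

The first result of this kind is due to Rost \cite{Rost}, for the totally asymmetric exclusion process. Rezakhanlou \cite{Rez91} obtained the Kruzhkov solution for a class of attractive processes with invariant product measures. In dimension one, the knowledge of the invariant measures was later dispensed with, see Sepp\"al\"ainen \cite{Sep} and Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS}. Growth models which preserve the order of the heights are studied in \cite{Rez02}. These works all rest on a monotone coupling.

\vskip0.1cm
Without monotonicity, there have been two approaches. The relative entropy method of Yau \cite{Yau} is very general (see \cite{OVY,KL,TV}), but it stops at the first shock. The stochastic compensated compactness of Fritz \cite{Fritz} and Fritz and T\'oth \cite{FT} goes beyond shocks, but it changes the model: one adds a symmetric generator whose rate tends to infinity with $N$. Reaching the shock regime for a fixed dynamics without monotonicity is a long-standing problem. To our knowledge, it was open even for \eqref{KLS} with $\eps=0$ and $\delta\neq0$ arbitrarily small.

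\vskip0.3cm
Our second result shows that the conclusion of Yau's method survives the shocks. Let $\eta(\rho)$ be the free energy of $\nu_\rho$, let $\lambda=\eta'$ be the chemical potential, and set
\[
\eta(\rho|b)=\eta(\rho)-\eta(b)-\lambda(b)(\rho-b).
\]
For a continuous function $b:[-\ell,\ell]\to(0,K)$, the local Gibbs measure $\nu^N_b$ is the probability on the configurations of $\{|i|\leq\ell N\}$ proportional to $\exp\big(\sum_i\lambda(b(i/N))\om_i-\sum_iV_i\big)$. Only the terms supported in this window are kept. We write $\Ent(\mu|\nu)=\sum\mu\log(\mu/\nu)$.

\begin{theorem}\label{cor}
In the setting of Theorem \ref{theo}, assume that $f$ is not identically zero. Let $t,\ell>0$, and let $\mu^{N,\ell}_t$ be the law of $(\om_i^N(Nt))_{|i|\leq\ell N}$. Then for every continuous $b:[-\ell,\ell]\to(0,K)$,
\[
\lim_{N\to\infty}\frac1N\Ent\big(\mu^{N,\ell}_t\,\big|\,\nu^N_b\big)=\int_{-\ell}^{\ell}\eta(u(t,x)|b(x))\,dx.
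\]
\end{theorem}

The right-hand side is arbitrarily small for suitable $b$ close to $u(t,\cdot)$. So the system is in local equilibrium at every positive time, even if it is not so initially. For exclusion processes, the convergence of the specific entropy was studied by Kosygina \cite{Kos}.

\vskip0.3cm
Yau's method is the microscopic form of the weak-strong uniqueness principle. For conservation laws, Chen, Krupa and Vasseur \cite{CKV} extended this principle to solutions with shocks, building on \cite{Leger,KV,KrV} (see \cite{CFK} for a quantitative version). Our proof resembles theirs in two respects. First, the relative entropy is multiplied by a weight, which is moved by shifts depending on the wild solution. Second, the resulting estimate is not used to measure the distance to the true solution. It transfers a structural property to the limit, and a classical uniqueness theorem does the rest.

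\vskip0.1cm
The shifts of \cite{CKV} come from front tracking and need strong traces, a hypothesis which cannot be removed for general systems \cite{Krupa}. Ours are level sets of the height function, and the structural property is that of being a viscosity solution. The passage from one entropy inequality to this property follows De Lellis, Otto and Westdickenberg \cite{DOW}, see also Panov \cite{Panov}. The new ingredient is an entropy inequality for the particle system in which the weight depends on the configuration (Proposition \ref{prop:a}). We do not treat several conserved quantities, nor profiles which violate (d).

\vskip0.3cm
Section \ref{sec:prelim} recalls the facts we need on Gibbs measures and viscosity solutions. Section \ref{sec:idea} explains the method, states Proposition \ref{main_prop}, and deduces Theorem \ref{theo} from it. The entropy flux is computed in Section \ref{sec:gibbs}. Section \ref{sec:block} proves a one-block estimate for conditional probabilities, and Section \ref{sec:weight} introduces the microscopic weight. Proposition \ref{main_prop} and Theorem \ref{cor} are proved in Section \ref{sec:proof}.

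\section{Preliminaries}\label{sec:prelim}

Adding $m$ inactive sites at each end of the blocks does not change $L$. So we assume from now on that \emph{a transition in a block never modifies its first $m$ or its last $m$ sites}. For a word $\xi\in S^n$, set
\[
H(\xi)=\sum_{j=m+1}^nV(\xi_{j-m},\dots,\xi_j).
\]
A transition $\om\to\om^{i,\xi}$ leaves $V_j$ unchanged for $j\notin B_i$, and changes $\sum_jV_j$ by $H(\xi)-H(\om_{B_i})$. The reflection $i\to-i$ preserves (a)--(c) and changes $f$ into $-f$. So we also assume that the functions in (d) are \emph{nondecreasing}.

\vskip0.1cm
The following facts are classical consequences of the Perron--Frobenius theorem, see \cite{Georgii,Ruelle}. A function is called local if it depends on finitely many sites.

\begin{lemma}\label{lem:gibbs}
For each $\lambda\in\RR$, there is a unique Gibbs measure $\nu$ with formal weight $\exp\sum_i(\lambda\om_i-V_i)$. It is a stationary Markov chain with memory $m$, and
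\begin{equation}\label{markov}
\log\nu(\om_i|\om_{<i})=\lambda\om_i-V_i-\Lambda(\lambda)+e_i-e_{i-1},\qquad e_i=e_\lambda(\om_{i-m+1},\dots,\om_i),
\end{equation}
for some function $e_\lambda$, where $\Lambda(\lambda)=\lim_n\frac1n\log\sum_{\xi\in S^n}\exp(\lambda\sum_j\xi_j-H(\xi))$. Correlations of local functions decay exponentially. The function $\Lambda$ and the mean of any local function $\phi$ are real analytic in $\lambda$, and
\begin{equation}\label{response}
\frac d{d\lambda}\int\phi\,d\nu=\sum_{j\in\ZZ}\Cov(\om_j,\phi).
\end{equation}
Finally, $\Lambda''>0$, and the density $\rho=\Lambda'(\lambda)$ ranges over $(0,K)$.
\end{lemma}

This defines $\nu_\rho$ and $\lambda(\rho)$ for $0<\rho<K$. We let $\nu_0$ and $\nu_K$ be the Dirac masses at the empty and at the full configuration. The free energy is $\eta(\rho)=\lambda\rho-\Lambda(\lambda)$, and it verifies $\eta'=\lambda$ and $\eta''>0$. No transition is possible in an empty or a full block. Conditioning one site on all the others, we find
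\begin{equation}\label{edge}
|f(\rho)|\leq C\min(\rho,K-\rho)\leq C'e^{-|\lambda(\rho)|}.
\end{equation}
The flux is continuous on $[0,K]$ and analytic in $(0,K)$. By (d) it is convex on $J$. Together with \eqref{edge}, this shows that it is Lipschitz on compact subsets of $J$.

\vskip0.3cm
We next recall the uniqueness theory which will identify the limit. Fix $R,T>0$, and let $\Omega=(0,T)\times(-R,R)$.

\begin{definition}[Viscosity solutions]
Let $F:\RR\to\RR$ be continuous. A function $w\in C(\overline\Omega)$ is a subsolution of $w_t+F(w_x)=0$ if $\varphi_t+F(\varphi_x)\leq0$ at every strict local maximum in $\Omega$ of $w-\varphi$, for every smooth $\varphi$. It is a supersolution if $\varphi_t+F(\varphi_x)\geq0$ at every strict local minimum. A solution has both properties.
\end{definition}

\begin{theorem}[From \cite{CL,BCD,KR}]\label{theo_HJ}
Let $F:\RR\to\RR$ be Lipschitz with constant $M$.
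\begin{itemize}
\item[(i)] If $w_1$ is a subsolution, $w_2$ is a supersolution, and $w_1\leq w_2$ at $t=0$, then $w_1\leq w_2$ for $|x|\leq R-Mt$.
\item[(ii)] Let $u$ be a bounded Kruzhkov solution of $u_t+(F(u))_x=0$. Then any Lipschitz function $w$ with $w_x=u$ and $w_t=-F(u)$ is a viscosity solution.
\end{itemize}
\end{theorem}

It is convenient to work on a finite state space. Let $\IN=\{i\in\ZZ:|i|\leq RN\}$. The \emph{truncated process} is the Markov chain on $S^{\IN}$ with the accelerated generator $N\sum_{B_i\subset\IN}L_i$. With probability $1-1/N$ it starts from the restriction of $\om^N(0)$, and with probability $1/N$ from the uniform law. We denote by $\mu_t$ its law at time $t$, and by $\EE$ the expectation. Every configuration has positive $\mu_t$-probability, for all $t\geq0$. The \emph{height function} of the truncated process is
\[
h_i=\sum_{j\in\IN,\ j\leq i}\om_j,\qquad h^N(t,x)=\frac1Nh_{\lfloor Nx\rfloor}(t).
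\]

\begin{lemma}\label{lem:limit}
There exists $v>0$, depending only on the rates, with the following properties.
\begin{itemize}
\item[(i)] The truncated process can be coupled with $t\mapsto\om^N(Nt)$ so that, with probability tending to one, they coincide on $\{|i|\leq(R-vT)N\}$ for all $t\leq T$.
\item[(ii)] Every subsequence of $h^N$ has a further subsequence which converges in law for the uniform norm on $\overline\Omega$. The limit $h$ is almost surely $K$-Lipschitz in $x$ and $Kv$-Lipschitz in $t$, with $h(0,x)=\int_{-R}^xu^0$.
\end{itemize}
\end{lemma}

The argument is standard, and is recalled in the appendix.

\section{Weighted relative entropy and shifts}\label{sec:idea}

Let $q$ be an entropy flux, that is, $q'=\lambda f'$. We will see in Section \ref{sec:gibbs} that $\eta$ and $q$ extend continuously to $[0,K]$. For $0<b<K$, the relative entropy flux is
\[
q(\rho;b)=q(\rho)-q(b)-\lambda(b)(f(\rho)-f(b)).
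\]
An entropy solution verifies $(\eta(u|b))_t+(q(u;b))_x\leq0$. Suppose that we multiply this inequality by a weight which jumps across a curve $X(t)$. The jump is then paired with the dissipation functional $q(u;b)-\dot X\eta(u|b)$. The method of $a$-contraction chooses the weight and the shift $X$ so that these terms have a sign. For us, the sign comes from the following form of Lax's formula for the entropy loss of a shock \cite{Lax}.

\begin{lemma}\label{lem:diss}
For every $b\in J\cap(0,K)$ and $\rho\in[0,K]$,
\[
f(\rho)\geq f(b)+f'(b)(\rho-b),\qquad (\rho-b)\,q(\rho;b)-(f(\rho)-f(b))\,\eta(\rho|b)\geq0.
\]
If $f\not\equiv0$, the first inequality is strict for $\rho\neq b$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(b,\rho)$, with $\sigma(b,b)=f'(b)$. The first inequality reads $(\rho-b)(\sigma-f'(b))\geq0$, and follows from (d). If equality holds at some $\rho\neq b$, then $f$ is affine between $b$ and $\rho$. By analyticity and $f(0)=f(K)=0$, this gives $f\equiv0$. Next, $f'(\rho)-\sigma=(\rho-b)\partial_\rho\sigma$, so for $0<\rho<K$,
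\[
\partial_\rho\big[q(\rho;b)-\sigma\eta(\rho|b)\big]=\partial_\rho\sigma\,\big[(\rho-b)(\lambda(\rho)-\lambda(b))-\eta(\rho|b)\big]=\partial_\rho\sigma\;\eta(b|\rho)\geq0.
\]
Hence $q(\rho;b)-\sigma\eta(\rho|b)$ has the sign of $\rho-b$, which is the second inequality.
\end{proof}

Let us first argue formally. Let $h_x=u$ and $h_t=-f(u)$, and consider the weight
\[
a=\chi\big(h(t,x)-bx+f(b)t\big),\qquad\chi\geq0,\quad\chi'\leq0.
\]
Its level sets form a continuum of shifts, with velocity $\sigma(b,u)$. Lemma \ref{lem:diss} gives the contraction property
\[
\frac d{dt}\int a\,\eta(u|b)\,dx\leq\int\chi'\cdot(u-b)\big[q(u;b)-\sigma(b,u)\eta(u|b)\big]\,dx\leq0.
\]
Since the weight is Lipschitz, no trace is involved.

\vskip0.1cm
For a particle system, the entropy is a function of the law, while the weight is a function of the configuration. It is not clear how to multiply one by the other. We split the entropy by the chain rule into the terms $\log\mu_t(\om_i|\om_{<i})$, reading the sites from left to right. The height $h_{i-1}$ is known before the site $i$ is read, and it is not changed by transitions occurring entirely on the left of $i$. Because of these two facts, each term can carry a weight depending on $h_{i-1}$, and the entropy production keeps its sign.

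\vskip0.1cm
The outcome is the following proposition. The variable $k$ stands for the macroscopic height, and $\rho$ for the density in a large microscopic box.

\begin{proposition}\label{main_prop}
Assume (a)--(c), and let $\om^N$ have an initial profile. Let $h$ be a limit in law of a subsequence of $h^N$. Then there exists a measure $\pi\geq0$ on $\overline\Omega\times\RR\times[0,K]$, with variables $(t,x,k,\rho)$, which has the following properties. Its marginal in $(t,x,k)$ is $dt\,dx\,\PP(h(t,x)\in dk)$. For every smooth function $a(t,x,k)$ which vanishes when $(t,x)$ is outside a compact subset of $\Omega$,
\begin{equation}\label{cons}
\int(\partial_xa+\rho\,\partial_ka)\,d\pi=0,\qquad\int(\partial_ta-f(\rho)\,\partial_ka)\,d\pi=0.
\end{equation}
If moreover $a\geq0$, then for every $b\in(0,K)$,
\begin{equation}\label{weighted}
\int\Big[(\partial_ta-f(\rho)\partial_ka)\,\eta(\rho|b)+(\partial_xa+\rho\,\partial_ka)\,q(\rho;b)\Big]\,d\pi\geq0.
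\end{equation}
\end{proposition}

The important point is that the velocity of the shifts and the relative entropy are evaluated at the same $\rho$, although $\rho$ may oscillate.

\begin{remark}\rm
Weights independent of $k$ only give a measure-valued solution with one entropy inequality, and this does not determine the limit. Take the totally asymmetric exclusion process with $f=\rho^2-\rho$, and the standing shock from $\frac12+s$ to $\frac12-s$, where $0<s<\frac12$. In the wedge $|x|<\theta t$, let $\rho$ take the values $\frac12\pm\sqrt{s^2+\theta s}$ with equal probabilities. The Rankine--Hugoniot condition holds on both sides of the wedge. The entropy inequalities there are strict for $\theta=0$, so they also hold for small $\theta>0$.
\end{remark}

We end the section by deducing the main theorem from Proposition \ref{main_prop}.

\begin{proof}[Proof of Theorem \ref{theo}]
Let $h$ be a limit given by Lemma \ref{lem:limit}, and let $\pi$ be as in Proposition \ref{main_prop}. The support of the law of $h$ is a compact set of uniformly Lipschitz functions. Let $h_*$ and $h^*$ be the pointwise minimum and maximum over this set. They are deterministic and Lipschitz, and are both equal to $\int_{-R}^xu^0$ at $t=0$. We have $h_*(t,x)\leq k\leq h^*(t,x)$ on the support of $\pi$.

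\vskip0.1cm
\noindent\emph{Step 1: touching $h_*$ from below.} Let $h_*-\varphi$ have a strict local minimum, equal to $0$, at $z_0\in\Omega$. Set $b=\varphi_x(z_0)$ and $\tau=-\varphi_t(z_0)$. We claim that
\begin{equation}\label{below}
b\in[0,K],\qquad|\tau|\leq\max|f|,\qquad\tau\leq f(b)\ \text{ if }b\in J.
\end{equation}
Choose a closed ball $\mathcal B\subset\Omega$ centered at $z_0$, with $h_*>\varphi$ on $\mathcal B\setminus\{z_0\}$. The sets $U_\delta=\mathcal B\cap\{h_*-\varphi\leq\delta\}$ shrink to $z_0$ as $\delta\to0$. Let $\theta\geq0$ be a cutoff function supported in $\mathcal B$ and equal to $1$ near $z_0$. Let $\chi$ be smooth, with $\chi'<0$ on $(-\infty,\delta)$ and $\chi=0$ on $[\delta,\infty)$. We use the weight
\[
a(t,x,k)=\theta(t,x)\,\chi(k-\varphi(t,x)).
\]
On the support of $\pi$, this weight and its derivatives vanish unless $(t,x)\in U_\delta$. So for small $\delta$, the derivatives of $\theta$ do not contribute, and $\pi$-almost everywhere
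\[
(\partial_ta,\partial_xa,\partial_ka)=\theta\,|\chi'(k-\varphi)|\,(\varphi_t,\varphi_x,-1).
\]
With positive probability, $h-\varphi<\delta$ near $z_0$. Hence the measure $\theta|\chi'(k-\varphi)|\pi$ is not zero. Normalize it, and let $\gamma$ be a weak limit point of its marginal in $\rho$ as $\delta\to0$. From \eqref{cons},
\begin{equation}\label{moments}
\int\rho\,d\gamma=b,\qquad\int f\,d\gamma=\tau.
\end{equation}
This gives the first two statements of \eqref{below}. If $b\in\{0,K\}$, then $\gamma$ is the Dirac mass at $b$, and $\tau=f(b)$. If $b\in J\cap(0,K)$, then \eqref{weighted} gives
\[
\int\big[(f(\rho)-\tau)\,\eta(\rho|b)-(\rho-b)\,q(\rho;b)\big]\,d\gamma\geq0.
\]
By Lemma \ref{lem:diss}, it follows that $(\tau-f(b))\int\eta(\rho|b)\,d\gamma\leq0$. If we had $\tau>f(b)$, then $\gamma$ would be the Dirac mass at $b$, which contradicts \eqref{moments}. This proves \eqref{below}.

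\vskip0.1cm
\noindent\emph{Step 2: touching $h^*$ from above.} Let $h^*-\varphi$ have a strict local maximum, equal to $0$, at $z_0$. The weight $\theta\chi(\varphi-k)$ gives \eqref{moments} in the same way. The first inequality of Lemma \ref{lem:diss} then yields
\begin{equation}\label{above}
b\in[0,K],\qquad|\tau|\leq\max|f|,\qquad\tau\geq f(b)\ \text{ if }b\in J.
\end{equation}

\vskip0.1cm
\noindent\emph{Step 3: comparison.} Let $\Pi$ be the projection of $\RR$ onto $I$, and set
\[
F_\pm(b)=f(\Pi b)\pm M\dist(b,I).
\]
Let $I'\subset J$ be a compact interval which is a neighborhood of $I$ in $[0,K]$. Take $M$ larger than the Lipschitz constant of $f$ on $I'$, and such that $M\dist(b,I)\geq2\max|f|$ for $b\in[0,K]\setminus I'$. Then $F_\pm$ are $M$-Lipschitz. By \eqref{below}, $h_*$ is a supersolution for $F_+$. By \eqref{above}, $h^*$ is a subsolution for $F_-$.

Define $\bar h$ by $\bar h_x=u$, $\bar h_t=-f(u)$ and $\bar h(0,-R)=0$. It is a viscosity solution for $f\circ\Pi$, by Theorem \ref{theo_HJ}(ii). Since $u$ takes its values in $I$, any test function touching $\bar h$ has $\varphi_x\in I$ at the contact point. So $\bar h$ is also a solution for $F_+$ and for $F_-$. Theorem \ref{theo_HJ}(i) gives $h^*\leq\bar h\leq h_*$ for $|x|\leq R-Mt$. Therefore, almost surely,
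\begin{equation}\label{ident}
h=\bar h\qquad\text{on }[0,T]\times\{|x|\leq R-MT\}.
\end{equation}
As this holds for every limit point, $h^N$ converges to $\bar h$ in probability, uniformly on this set. The constants $M$ and $v$ do not depend on $R$. Given $\phi\in C^1_c(\RR)$, we take $R$ large, sum by parts, and use Lemma \ref{lem:limit}(i). The case $\phi\in C_c(\RR)$ follows by uniform approximation.
\end{proof}

It remains to prove Proposition \ref{main_prop}. Only (a)--(c) are needed for this.

\section{Relative entropy for the Gibbs states}\label{sec:gibbs}

This section expresses $\eta$ and $q$ as averages of microscopic quantities. The Gibbs measures are not invariant for a single operator $L_i$, and the defect is
\[
A(\zeta)=\sum_{\xi\in S^r}\big[c(\xi,\zeta)e^{H(\zeta)-H(\xi)}-c(\zeta,\xi)\big],\qquad A_i=A(\om_{B_i}).
\]
Indeed, by the Gibbs property and (a), for every local function $\phi$,
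\begin{equation}\label{adjoint}
E_\rho[L_i\phi]=E_\rho[A_i\phi].
\end{equation}
The identity for $q$ in the next lemma is of a known type. See \cite{TV} for product measures, and \cite{Var} for the exclusion process.

\begin{lemma}\label{lem:G}
There exists $G:S^{r-1}\to\RR$ such that, with $G_i=G(\om_{i+1},\dots,\om_{i+r-1})$,
\begin{equation}\label{grad}
A_i=G_i-G_{i+1}.
\end{equation}
For $0<\rho<K$, and for every local function $\phi$ with translates $\phi_j$,
\begin{equation}\label{stat}
\sum_{j\in\ZZ}E_\rho[L_0\phi_j]=0,\qquad E_\rho[\om_0G_0]=\rho\,E_\rho[G_0].
\end{equation}
Moreover, $q(\rho)=\lambda(\rho)f(\rho)+E_\rho[G_0]$ verifies $q'=\lambda f'$.
\end{lemma}

\begin{proof}
Assumption (c) says that $\sum_iA_i=0$ for every configuration on a large ring. Since $A(0,\dots,0)=0$, the same is true for every configuration on $\ZZ$ with finitely many particles. Define
\[
G(\zeta_1,\dots,\zeta_{r-1})=\sum_{j=1}^{r-1}A(\zeta_j,\dots,\zeta_{r-1},0,\dots,0).
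\]
Apply $\sum_iA_i=0$ to the words $(\zeta_1,\dots,\zeta_r)$ and $(\zeta_1,\dots,\zeta_{r-1})$, extended by zeros, and subtract. The blocks which start on the left of $\zeta_1$ cancel, and we obtain \eqref{grad}.

For $n$ large, \eqref{adjoint} and \eqref{grad} give $E_\rho[L\phi]=E_\rho[\phi(G_{-n}-G_n)]$. This tends to $0$ by the decay of correlations. The first identity of \eqref{stat} follows by translation invariance. For $i\geq0$ we have $L_i\om_0=0$, hence $E_\rho[\om_0G_i]=E_\rho[\om_0G_{i+1}]$. Letting $i\to\infty$ gives the second identity.

Finally, \eqref{adjoint} shows that $E_\rho[A_0]=0$, and that $E_\rho[A_0\om_j]=0$ for $j\notin B_0$. With $g_j=\Cov(\om_j,G_0)$, we get from \eqref{flux} and \eqref{response}
\[
f=\sum_{j\in\ZZ}j\Cov(\om_j,A_0)=\sum_{j\in\ZZ}j(g_j-g_{j-1})=-\sum_{j\in\ZZ}g_j=-\frac d{d\lambda}E_\rho[G_0].
\]
This is equivalent to $q'=\lambda f'$.
\end{proof}

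From now on $q$ denotes this particular entropy flux. By \eqref{edge}, it extends continuously to $[0,K]$, with $q(\rho)=E_\rho[G_0]$ at the endpoints. Set
\[
d_j=\log\nu_\rho(\om_j|\om_{<j})+V_j.
\]
By \eqref{markov}, $E_\rho[d_j]=\eta(\rho)$. The entropy of one site tends to zero as $\rho\to0$ or $K$. So $\eta$ extends continuously to $[0,K]$, and this formula holds also at the endpoints.

The next proposition evaluates, at equilibrium, the terms which will be produced by the variations of the weight.

\begin{proposition}\label{prop:flux}
For all $\alpha,\beta\in\RR$ and $\rho\in[0,K]$,
\[
E_\rho\Big[(\alpha+\beta\om_0)G_0+L_0\sum_{1\leq l<j\leq r}(\alpha+\beta\om_l)\,d_j\Big]=(\alpha+\beta\rho)\,q(\rho)-\beta f(\rho)\,\eta(\rho).
\]
For $\rho\in\{0,K\}$ all the rates vanish, and the term with $L_0$ is understood to be zero.
\end{proposition}

\begin{proof}
The statement is clear at the endpoints, so let $0<\rho<K$. Write $w_l=\alpha+\beta\om_l$. By \eqref{markov}, $d_j=\lambda\om_j-\Lambda+e_j-e_{j-1}$. The terms in $e$ sum to
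\[
e_r\sum_{l=1}^rw_l-\sum_{l=1}^rw_le_l.
\]
The transitions in $B_0$ preserve the first product, and preserve $w_le_l$ for $l\notin B_0$. By \eqref{stat}, these terms contribute nothing. Up to a constant, the other terms sum to
\[
\alpha\lambda\sum_{j=1}^r(j-1)\om_j+\frac{\beta\lambda}2\Big[\Big(\sum_{j=1}^r\om_j\Big)^2-\sum_{j=1}^r\om_j^2\Big]-\beta\Lambda\sum_{l=1}^r(r-l)\om_l.
\]
We apply $E_\rho L_0$. The bracket contributes nothing, by (a) and \eqref{stat}. By \eqref{flux}, the rest gives $(\alpha\lambda+\beta\Lambda)f$. Using \eqref{stat} once more, the expectation in the statement is
\[
(\alpha+\beta\rho)E_\rho[G_0]+(\alpha\lambda+\beta\Lambda)f=(\alpha+\beta\rho)\,q-\beta f\,(\lambda\rho-\Lambda).\qedhere
\]
\end{proof}

\section{Modified one-block estimate}\label{sec:block}

The one-block estimate \cite{GPV,KL} describes the configuration near a typical site. We need in addition its conditional law given \emph{all} the sites on its left. For the truncated process, set
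\[
P^n_i(\zeta)=\mu_t\big((\om_{i+1},\dots,\om_{i+n})=\zeta\ \big|\ \om_{\leq i}\big),\qquad\zeta\in S^n.
\]
We start from the usual bound on the entropy production. For $B_i\subset\IN$ and $n\in\IN$ with $n\geq i+r$, define
\[
\Delta^{i,\xi}_n(\om)=\log\frac{\mu_t(\om^{i,\xi}_{\leq n})}{\mu_t(\om_{\leq n})}+H(\xi)-H(\om_{B_i}),\qquad\Theta(s)=e^s-1-s\geq0.
\]
Here $\mu_t(\om_{\leq n})$ denotes a marginal of $\mu_t$. We abbreviate $c^{i,\xi}=c(\om_{B_i},\xi)$. Let $w$ be a function of $\om_{\leq i}$. Exchanging the names of $\xi$ and $\om_{B_i}$ shows that $\EE[w\sum_\xi c^{i,\xi}(e^{\Delta_n^{i,\xi}}-1)]=\EE[wA_i]$. Therefore
\begin{equation}\label{exchange}
\EE\Big[w\sum_\xi c^{i,\xi}\Delta^{i,\xi}_n\Big]=\EE[wA_i]-\EE\Big[w\sum_\xi c^{i,\xi}\,\Theta(\Delta^{i,\xi}_n)\Big].
\end{equation}

\begin{lemma}\label{lem:prod}
For every fixed $n\geq r$,
\[
\lim_{N\to\infty}\frac1N\int_0^T\sum_i\EE\sum_\xi c^{i,\xi}\Big(\big|\Delta^{i,\xi}_{i+n}\big|+\big|e^{\Delta^{i,\xi}_{i+n}}-1\big|\Big)\,dt=0,
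\]
where the sum runs over the $i$ such that $i+1$ and $i+n$ belong to $\IN$.
\end{lemma}

\begin{proof}
Let $n_*=\max\IN$, and let $\mathcal S(t)=\EE[\log\mu_t(\om)+H(\om)]$. Then $|\mathcal S|\leq CN$. Since $\EE[\partial_t\log\mu_t]=0$, \eqref{exchange} gives
\[
\frac1N\mathcal S'(t)=\sum_i\EE[A_i]-\sum_i\EE\sum_\xi c^{i,\xi}\,\Theta(\Delta^{i,\xi}_{n_*}).
\]
The first sum telescopes by \eqref{grad}. So the time integral of the second sum is bounded independently of $N$. Now $\exp\Delta^{i,\xi}_{i+n}$ is the conditional expectation of $\exp\Delta^{i,\xi}_{n_*}$ given $\om_{\leq i+n}$, and $z\mapsto z-1-\log z$ is convex. By Jensen's inequality, the same bound holds with $i+n$ in place of $n_*$. We conclude with the inequality $|s|+|e^s-1|\leq\delta+C_\delta\Theta(s)$, valid for every $\delta>0$.
\end{proof}

Choose $(t,i)$ uniformly in $[0,T]\times\IN$, and then $\om$ with law $\mu_t$. Let $Q_N$ be the law of
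\[
\Big(t,\ \frac iN,\ \frac{h_i}N,\ (\om_{i+j})_{j\in\ZZ},\ (P^n_{i+j})_{j\in\ZZ,\,n\geq1}\Big).
\]
The entries which involve sites outside $\IN$ are given arbitrary fixed values. For a given entry, this happens with probability $O(1/N)$. The $Q_N$ are probabilities on a compact metrizable space. Let $Q$ be a limit point, with expectation $E_Q$ and coordinates $(t,x,k,(\om_j),(P^n_j))$.

Since $|h_{i+1}-h_i|\leq K$, the law $Q$ is invariant under the translation $j\to j+1$, with $(t,x,k)$ kept fixed. By the ergodic theorem, $Q$-almost surely,
\begin{equation}\label{rho}
\rho:=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\om_j=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\om_{-j}
\end{equation}
is well defined.

\begin{proposition}\label{prop:block}
$Q$-almost surely, $P^n_0=\nu_\rho(\,\cdot\,|\om_{\leq0})$ on $S^n$ for every $n$. Conditionally on $(t,x,k,\rho)$, the law of $(\om_j)_{j\in\ZZ}$ is $\nu_\rho$.
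\end{proposition}

\begin{proof}
Let $\mathcal G_j$ be the $\sigma$-field generated by $(t,x,k)$ and by the $\om_l$, $P^n_l$ with $l\leq j$ and $n\geq1$. By \eqref{rho}, $\rho$ is $\mathcal G_j$-measurable for every $j$. We first record three properties of $Q$.

\vskip0.1cm
(i) \emph{$P^n_j$ is the conditional law of $(\om_{j+1},\dots,\om_{j+n})$ given $\mathcal G_j$.} It is enough to test this against continuous functions of finitely many generators of $\mathcal G_j$. For $Q_N$, the corresponding identity is exact away from the ends of $\IN$, once $h_i/N$ is replaced by $h_{i+j}/N$. The error vanishes in the limit.

\vskip0.1cm
(ii) \emph{$P_0^n(\om_1,\dots,\om_n)=\prod_{j=1}^nP^1_{j-1}(\om_j)$.} This is a closed condition, and it holds with $Q_N$-probability tending to one.

\vskip0.1cm
(iii) Call two words of length $n>2r$ equivalent if they have the same sum, the same first $r$ letters, and the same last $r$ letters. \emph{Then $P^n_0(\zeta)e^{H(\zeta)}$ is constant on each equivalence class.} Indeed, let $\zeta'$ be obtained from $\zeta$ by a transition of positive rate which writes $\xi$ at the positions $j+1,\dots,j+r$. Then
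\[
\EE\big|P^n_i(\zeta')e^{H(\zeta')-H(\zeta)}-P^n_i(\zeta)\big|=\EE\Big[\mathbf 1_{\{(\om_{i+1},\dots,\om_{i+n})=\zeta\}}\big|e^{\Delta^{i+j,\xi}_{i+n}}-1\big|\Big].
\]
By Lemma \ref{lem:prod}, the average over $(t,i)$ tends to zero. Hence $P^n_0e^H$ takes the same value at $\zeta$ and $\zeta'$, $Q$-almost surely. Two equivalent words are joined by nearest-neighbor moves within the positions $r+1,\dots,n-r$. By (b), each of these moves, or its inverse, is a transition of the above type.

\vskip0.1cm
On the invariant events $\{\rho=0\}$ and $\{\rho=K\}$, the configuration is almost surely empty or full, and the proposition follows from (i). Fix $\delta>0$, let $\mathcal O=\{\delta\leq\rho\leq K-\delta\}$, and define on $\mathcal O$
\[
Y_n=\log\frac{P_0^n(\om_1,\dots,\om_n)}{\nu_\rho(\om_1,\dots,\om_n|\om_{\leq0})}.
\]
By (i), (ii) and translation invariance,
\begin{equation}\label{linear}
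E_Q\big[\mathbf 1_{\mathcal O}\Ent\big(P_0^n\,\big|\,\nu_\rho(\cdot|\om_{\leq0})\big)\big]=E_Q[\mathbf 1_{\mathcal O}Y_n]=n\,E_Q[\mathbf 1_{\mathcal O}Y_1].
\end{equation}
Let $\mathcal C_n$ be the equivalence class of $(\om_1,\dots,\om_n)$. By (iii) and \eqref{markov}, the measures $P_0^n$ and $\nu_\rho(\cdot|\om_{\leq0})$ are proportional on $\mathcal C_n$. Hence
\[
Y_n\leq-\log\nu_\rho(\mathcal C_n|\om_{\leq0})\leq C_\delta\,n.
\]
We claim that the middle term is $o(n)$ almost surely on $\mathcal O$. By the law of large numbers for the chain \eqref{markov}, there exist $\eps_n\to0$ such that the words with $|\sum_j\zeta_j-n\rho|\leq\eps_nn$ have probability at least $1/2$. Because of \eqref{rho}, each of them can be turned into a word of $\mathcal C_n$ by changing $o(n)$ letters. Changing one letter modifies the probability by a bounded factor. A given word of $\mathcal C_n$ is obtained in this way from at most $e^{o(n)}$ words. This proves the claim.

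By dominated convergence, the quantity \eqref{linear} is at most $o(n)$. It is nonnegative and linear in $n$, so it is zero. Since $\delta$ is arbitrary, the first statement follows.

Consequently, given $\mathcal G_{-n}$, the sequence $(\om_j)_{j>-n}$ is the Markov chain \eqref{markov}. Letting $n\to\infty$, the convergence of this chain to equilibrium gives the second statement.
\end{proof}

\section{The weight function $a$}\label{sec:weight}

Let $a(t,x,k)\geq0$ be smooth, and equal to zero for $x$ outside a compact subset of $(-R,R)$. We define the microscopic weights, the local entropies, and the weighted entropy by
\[
a_j=a\Big(t,\frac jN,\frac{h_{j-1}}N\Big),\qquad D_j=\log\mu_t(\om_j|\om_{<j})+V_j,\qquad\mathcal E_N(t)=\frac1N\sum_j\EE[a_jD_j].
\]
We take $N$ so large that $a_j=0$ within distance $2r$ of the ends of $\IN$. No boundary term will then appear.

\begin{proposition}\label{prop:a}
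For every $t\in[0,T]$,
\[
\mathcal E_N'(t)\leq\frac1N\sum_j\EE[(\partial_ta_j)D_j]+\sum_i\EE\Big[(a_{i+1}-a_i)\,G_i+L_i\sum_{j\in B_i}(a_j-a_{i+1})D_j\Big].
\]
\end{proposition}

\begin{proof}
The weight $a_j$ is a function of $\om_{<j}$, and
\[
\EE\big[\partial_tD_j\,\big|\,\om_{<j}\big]=\sum_{s\in S}\partial_t\,\mu_t(s|\om_{<j})=0.
\]
Hence $\EE[a_j\partial_tD_j]=0$, and the forward equation gives
\begin{equation}\label{deriv}
\mathcal E_N'(t)=\frac1N\sum_j\EE[(\partial_ta_j)D_j]+\sum_i\sum_j\EE[L_i(a_jD_j)].
\end{equation}
We fix $i$, and distinguish three positions of the site $j$ with respect to the block $B_i$.

\vskip0.1cm
\noindent\textbf{(i)} If $j\leq i$, then $a_jD_j$ does not depend on $\om_{B_i}$, and $L_i(a_jD_j)=0$.

\vskip0.1cm
\noindent\textbf{(ii)} If $j>i+r$, then a transition in $B_i$ changes neither $V_j$ nor $\om_j$. By (a), it does not change $h_{j-1}$, and so it preserves $a_j$. Both $a_j$ and $c^{i,\xi}$ are functions of $\om_{<j}$. Conditioning on $\om_{<j}$, we find
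\[
\EE[L_i(a_jD_j)]=-\EE\Big[a_j\sum_\xi c^{i,\xi}\Ent\Big(\mu_t(\cdot\,|\om_{<j})\,\Big|\,\mu_t(\cdot\,|\om^{i,\xi}_{<j})\Big)\Big]\leq0,
\]
where the two measures are conditional laws of the site $j$.

\vskip0.1cm
\noindent\textbf{(iii)} For the sites of the block, we write
\[
\sum_{j\in B_i}a_jD_j=a_{i+1}\sum_{j\in B_i}D_j+\sum_{j\in B_i}(a_j-a_{i+1})D_j.
\]
The factor $a_{i+1}$ is a function of $\om_{\leq i}$. By the chain rule, the transition $\om\to\om^{i,\xi}$ changes $\sum_{j\in B_i}D_j$ by exactly $\Delta^{i,\xi}_{i+r}$. So \eqref{exchange} and \eqref{grad} give
\[
\EE\Big[L_i\Big(a_{i+1}\sum_{j\in B_i}D_j\Big)\Big]\leq\EE[a_{i+1}(G_i-G_{i+1})].
\]

We insert the three cases in \eqref{deriv}, and sum by parts in the terms containing $G$.
\end{proof}

\section{Proof of Proposition \ref{main_prop} and Theorem \ref{cor}}\label{sec:proof}

Take a subsequence along which $h^N$ converges in law to $h$, and $Q_N$ converges to $Q$. We define $\pi$ as $2RT$ times the law of $(t,x,k,\rho)$ under $Q$. Its marginal in $(t,x,k)$ is $dt\,dx\,\PP(h(t,x)\in dk)$. We first pass to the limit in Proposition \ref{prop:a}.

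\begin{lemma}\label{lem:pass}
For $a$ as in Section \ref{sec:weight} and $0\leq t_1<t_2\leq T$, we have along the subsequence
\[
\limsup_{N\to\infty}\big[\mathcal E_N(t_2)-\mathcal E_N(t_1)\big]\leq\int_{\{t_1<t<t_2\}}\big[(\partial_ta-f(\rho)\partial_ka)\,\eta(\rho)+(\partial_xa+\rho\,\partial_ka)\,q(\rho)\big]\,d\pi.
\]
\end{lemma}

\begin{proof}
The functions $D_j$ are unbounded, so we begin with their uniform integrability. Let $Z_i=-\log P^r_i(\om_{B_i})\geq0$. Then $\mu_t(Z_i>s)\leq(K+1)^re^{-s}$. The logarithms of conditional probabilities are nonpositive, so each of them is controlled by their sum over the block. Hence, for $j\in B_i$,
\[
|D_j(\om)|\leq C+Z_i,\qquad|D_j(\om^{i,\xi})|\leq C+Z_i+|\Delta^{i,\xi}_{i+r}|.
\]
With Lemma \ref{lem:prod}, this shows that $D_j(\om)$ and $c^{i,\xi}D_j(\om^{i,\xi})$ are uniformly integrable under the measures $Q_N$.

Let $\alpha$ and $\beta$ be the values of $\partial_xa$ and $\partial_ka$ at $(t,i/N,h_i/N)$. They are not affected by the transitions in $B_i$. For $j\in B_i$, and uniformly in the configuration,
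\begin{equation}\label{taylor}
a_{i+1}-a_i=\frac{\alpha+\beta\om_i}N+O(N^{-2}),\qquad a_j-a_{i+1}=\sum_{i<l<j}\frac{\alpha+\beta\om_l}N+O(N^{-2}).
\end{equation}
We integrate Proposition \ref{prop:a} in time, and translate the site $i$ to the origin. By the bounds above, the remainders contribute $O(1/N)$. We obtain
\[
\mathcal E_N(t_2)-\mathcal E_N(t_1)\leq2RT\int_{\{t_1<t<t_2\}}\Psi\,dQ_N+o(1),
\]
where
\[
\Psi=(\partial_ta)\,D_1+(\alpha+\beta\om_0)G_0+L_0\sum_{1\leq l<j\leq r}(\alpha+\beta\om_l)D_j.
\]
This is a fixed function of the coordinates of $Q_N$. Indeed, for $1\leq j\leq r$ and with $P^0_0=1$,
\[
D_j(\om^{0,\xi})=\log\frac{P^j_0(\xi_1,\dots,\xi_j)}{P_0^{j-1}(\xi_1,\dots,\xi_{j-1})}+V_j(\om^{0,\xi}).
\]
By Proposition \ref{prop:block}, $\Psi$ is continuous at $Q$-almost every point. If $0<\rho<K$, this is because all the $P^j_0$ are positive. If $\rho\in\{0,K\}$, then $P^1_0(\om_1)=1$ and the block $B_0$ is empty or full, so the term with $L_0$ vanishes in a neighborhood of the point. Together with the uniform integrability, this lets us replace $Q_N$ by $Q$ in the limit.

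By Proposition \ref{prop:block} again, $D_j$ coincides under $Q$ with the function $d_j$ of Section \ref{sec:gibbs}, and $\om$ has law $\nu_\rho$ given $(t,x,k,\rho)$. Proposition \ref{prop:flux} gives
\[
E_Q[\Psi\,|\,t,x,k,\rho]=(\partial_ta)\,\eta(\rho)+(\partial_xa+\rho\,\partial_ka)\,q(\rho)-(\partial_ka)f(\rho)\eta(\rho).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{main_prop}]
Let $a$ vanish when $(t,x)$ is outside a compact subset of $\Omega$. We have $\sum_i(a_{i+1}-a_i)=0$. With \eqref{taylor} and Proposition \ref{prop:block}, this gives the first identity of \eqref{cons}. Next, the forward equation and Taylor's formula give
\[
\frac d{dt}\,\frac1N\sum_i\EE\,a\Big(t,\frac iN,\frac{h_i}N\Big)=\frac1N\sum_i\EE\big[\partial_ta+(\partial_ka)\,Lh_i\big]+O(1/N).
\]
Only the blocks containing both $i$ and $i+1$ contribute to $Lh_i$. So $Lh_i$ is a translate of a local function, whose mean under $\nu_\rho$ is
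\[
\sum_{n=1}^{r-1}E_\rho\big[L_0(\om_1+\dots+\om_n)\big]=E_\rho\Big[L_0\sum_{l=1}^r(r-l)\om_l\Big]=-f(\rho).
\]
Integrating in time and passing to the limit gives the second identity of \eqref{cons}.

Now let $a\geq0$. Lemma \ref{lem:pass} on $[0,T]$ gives \eqref{weighted} with $(\eta,q)$ in place of $(\eta(\cdot|b),q(\cdot;b))$. The two integrals differ by a linear combination of the integrals in \eqref{cons} and of $\int(\rho\,\partial_ta+f(\rho)\partial_xa)\,d\pi$. This last integral vanishes as well. To see it, let $\tilde a=\int_0^ka\,dk'$, apply the first identity of \eqref{cons} to $\partial_t\tilde a$ and the second one to $\partial_x\tilde a$, and subtract.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cor}]
Denote by $T$ the time in the statement, and take $R>\ell+1+(M+v)T$, with $M$ as in \eqref{ident}. Let $\om_W$ be the restriction of the configuration to the window $\{|i|\leq\ell N\}$, and set
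\[
\mathcal F_N=\frac1N\sum_{\om_W}\mu_T^{N,\ell}(\om_W)\big[\log\mu_T^{N,\ell}(\om_W)+H(\om_W)\big].
\]
Cutting the window into short macroscopic intervals, we see from Lemma \ref{lem:gibbs} that the normalizing constant of $\nu_b^N$ is $\exp(N\int_{-\ell}^\ell\Lambda(\lambda(b))\,dx+o(N))$. So Theorem \ref{theo} gives
\[
\frac1N\Ent(\mu_T^{N,\ell}|\nu^N_b)=\mathcal F_N-\int_{-\ell}^\ell\eta(u(T,x))\,dx+\int_{-\ell}^\ell\eta(u(T,x)|b(x))\,dx+o(1).
\]
The left-hand side is nonnegative for every $b$, and the last integral can be made arbitrarily small. Hence $\liminf\mathcal F_N\geq\int_{-\ell}^\ell\eta(u(T,x))\,dx$. It remains to prove the matching upper bound, and we may do so along a subsequence as above.

By Lemma \ref{lem:limit}(i), $\mu_T^{N,\ell}$ is within $o(1)$, in total variation, of the corresponding marginal of $\mu_T$. The window has $e^{O(N)}$ configurations, so the two entropies differ by $o(N)$. By the chain rule, and because conditioning on more sites decreases the Shannon entropy,
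\begin{equation}\label{window}
\mathcal F_N\leq\frac1N\sum_{|j|\leq\ell N}\EE[D_j]\Big|_{t=T}+o(1).
\end{equation}

By \eqref{ident}, $k=\bar h(t,x)$ holds $\pi$-almost everywhere in $\{|x|<\ell+1\}$. Use \eqref{cons} with $a=k\,\psi(t,x)$, where $\psi$ is a test function supported in this region. It shows that, given $(t,x)$, the means of $\rho$ and $f(\rho)$ are $u(t,x)$ and $f(u(t,x))$. Therefore $\rho=u(t,x)$ almost everywhere in this region. This is immediate where $u\in\{0,K\}$, and follows from the strict inequality of Lemma \ref{lem:diss} elsewhere.

Let $\theta\geq0$ be smooth and supported in $(-\ell-1,\ell+1)$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,T-\delta]$ and $\zeta(T)=1$. Lemma \ref{lem:pass} with $a=\zeta(t)\theta(x)$ gives
\[
\limsup_{N\to\infty}\frac1N\sum_j\theta\Big(\frac jN\Big)\EE[D_j]\Big|_{t=T}\leq\int_{T-\delta}^T\zeta'(t)\int\theta\,\eta(u(t,x))\,dx\,dt+C_\theta\,\delta.
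\]
The Kruzhkov solution is continuous in time with values in $L^1_{\rm loc}$. So the right-hand side tends to $\int\theta\,\eta(u(T,x))\,dx$ as $\delta\to0$. Finally, $|\EE[D_j]|\leq\log(K+1)+\max|V|$, so we can let $\theta$ converge in $L^1$ to the indicator function of $[-\ell,\ell]$. With \eqref{window}, this gives the upper bound.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:limit}}

Let $c_*=\max_\zeta\sum_\xi c(\zeta,\xi)$ and $v=r^2c_*$. Attach to each block an independent Poisson clock of rate $Nc_*$. When it rings, the word $\zeta$ in the block is replaced by $\xi$ with probability $c(\zeta,\xi)/c_*$. We use the same clocks and the same random choices for the two processes. With probability at least $1-1/N$, they agree initially on $\IN$.

Place a marker on the bond just to the left of $\IN$. Move it $r$ steps to the right whenever the clock of a block containing its bond rings. There are $r-1$ such blocks, so its moves form a Poisson process of rate $(r-1)Nc_*$. Do the same from the right end. As long as the markers have not crossed, the two processes agree between them. By the law of large numbers, with probability tending to one, each marker travels less than $vTN$ before time $T$. This proves (i).

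For (ii), we have $|h^N(t,x)-h^N(t,x')|\leq K|x-x'|+K/N$. The height $h_i$ changes only when one of $r-1$ clocks rings, and then by at most $Kr$. Hence, for fixed $x$ and $s<s'$, the oscillation of $h^N(\cdot,x)$ on $[s,s']$ is at most $Kv(s'-s)$, with probability tending to one. By Definition \ref{def:profile}, $h^N(0,x)$ converges in probability to $\int_{-R}^xu^0$. Using these facts on finer and finer finite grids, we see that the uniform distance from $h^N$ to the compact set of Lipschitz functions described in (ii) tends to zero in probability. The conclusion follows from Prokhorov's theorem. \qed

\end{document}
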